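\documentclass[12pt]{amsart}
\usepackage{geometry, amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\def\leq{\leqslant} \def\geq{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Automorphic induction and base change for quartic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/F$ be any quartic extension of number fields. We show that every Hecke character of $K$ has an automorphic induction to $\GL_4$ over $F$, and that every cusp form on $\GL_2$ or $\GL_3$ over $F$ has a base change to $K$.

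Non-normal cubic extensions were treated by Jacquet, Piatetski-Shapiro and Shalika (1979, 1981). Their method becomes circular in degree four. We break the circle with the exterior square lift when the Galois group is $A_4$, and with a descent to $K$ when it is $S_4$. In particular the strong Artin conjecture holds for all monomial representations of dimension four.
\end{abstract}

\maketitle

\section{Introduction}

Two basic cases of Langlands' functoriality conjecture are attached to an extension of number fields $K/F$ of degree $d$. \emph{Automorphic induction} predicts that for every Hecke character $\theta$ of $K$ the representation
\begin{equation} \label{eq:ind}
\Ind_K^F \theta : W_F \longrightarrow \GL_d(\C)
\end{equation}
of the Weil group corresponds to an automorphic representation of $\GL_d(\A_F)$. \emph{Base change} predicts that restricting the local parameters of a cusp form on $\GL_n(\A_F)$ produces an automorphic representation of $\GL_n(\A_K)$. For cyclic extensions both are theorems of Langlands~\cite{Langlands} and Arthur--Clozel~\cite{AC}. For non-normal cubic extensions Jacquet, Piatetski-Shapiro and Shalika established automorphic induction~\cite{JPSS1} and base change for $\GL_2$~\cite{JPSS2}. The latter is the input in Tunnell's proof of the octahedral case of Artin's conjecture~\cite{Tunnell}.

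A quartic extension with an intermediate field is covered by the cyclic theory. For all other quartic extensions the Galois closure has group $A_4$ or $S_4$, and to our knowledge the automorphy of \eqref{eq:ind} was known only for special characters $\theta$. We prove it in general.

\begin{theorem} \label{thm:induction}
Let $K/F$ be an extension of number fields of degree four and let $\theta$ be a unitary Hecke character of $K$. There is an isobaric automorphic representation $\pi$ of $\GL_4(\A_F)$ that corresponds to $\Ind_K^F \theta$ at every place of $F$. In particular $L(s, \pi) = L(s, \theta)$. The representation $\pi$ is cuspidal if and only if $\Ind_K^F \theta$ is irreducible.
\end{theorem}

The converse theorem for $\GL_3$ requires only twists by characters, which is why the cubic case is accessible. The converse theorem for $\GL_4$ also requires twists by $\GL_2$. To control these one needs base change for $\GL_2$ along $K/F$, and the converse theorem reduces that in turn to Theorem \ref{thm:induction}. For $A_4$ we enter this circle on the side of induction, using the fact that the exterior square of \eqref{eq:ind} is induced from the cyclic cubic resolvent. For $S_4$ we enter it on the side of base change, by running Tunnell's argument over the field $K$. We therefore obtain base change at the same time.

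\begin{theorem} \label{thm:basechange}
Let $K/F$ be a tower of extensions of number fields, each of degree at most four. Let $\pi$ be a unitary cuspidal representation of $\GL_n(\A_F)$ with $n \leq 3$. There is an isobaric automorphic representation of $\GL_n(\A_K)$ that is the local base change of $\pi$ at every place of $K$.
\end{theorem}

We record three consequences. First, by \cite{BCDT} and Theorem \ref{thm:basechange}, every elliptic curve over $\mathbb{Q}$ is automorphic over every quartic field, whatever its signature. Second, Theorem \ref{thm:induction} is the strong Artin conjecture for monomial representations of dimension four, and together with a theorem of Ramakrishnan~\cite{Ramakrishnan} it gives the following.

\begin{corollary} \label{cor:four}
Let $\rho$ be an irreducible four-dimensional Artin representation of a number field $F$. Suppose that its projective image is solvable and of order prime to $5$. Then $\rho$ corresponds at almost all places to a cuspidal representation of $\GL_4(\A_F)$.
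\end{corollary}

Third, quartic base change for $\GL_3$ does for the Hessian group of order $216$ what cubic base change for $\GL_2$ does for the octahedral group.

\begin{theorem} \label{thm:three}
Let $\rho$ be an irreducible three-dimensional Artin representation of a number field $F$ with solvable image. There is a cuspidal representation of $\GL_3(\A_F)$ that corresponds to $\rho$ at all finite places outside a set $\mathcal{B}$ with $\sum_{v \in \mathcal{B}} q_v^{-1} < \infty$, where $q_v$ is the norm of $v$.
\end{theorem}

Theorem \ref{thm:three} falls short of the strong Artin conjecture, since we cannot show that $\mathcal{B}$ is finite. The difficulty is confined to the places at which Frobenius has projective order four. We also do not know how to extend Theorem \ref{thm:induction} to degree five or Theorem \ref{thm:basechange} to $n = 4$.

The closest earlier work is that of Martin~\cite{Martin2, MartinThesis}, who proved the automorphy of \eqref{eq:ind} for certain characters of finite order, in particular when the projective image is an extension of $A_4$ by the Klein four-group. The idea of using Kim's exterior square lift to remove the ambiguity in a cyclic descent on $\GL_4$ is his~\cite{Martin1, Martin2}, and it is modelled on Langlands' use of the adjoint lift in the tetrahedral case. Harris~\cite{Harris} obtained non-normal automorphic induction for a class of algebraic characters of CM fields, and Kim~\cite{Kim2} gave a quintic example. Dieulefait~\cite{Dieulefait} proved base change of classical holomorphic newforms to totally real fields. Representations of the kind that occur in Theorem \ref{thm:three} were studied by Lapid~\cite{Lapid}, who related their automorphy to the adjoint lift. Gan~\cite{Gan} has constructed that lift for cusp forms on $\GL_3$ with a discrete series component. In Theorem \ref{thm:three} we claim novelty only for the group of order $216$.

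\subsection{Notation}
All Hecke characters and all representations of global Weil groups are unitary. For a place $v$ of a number field $k$ we put $\mathcal{W}_v = W_{k_v} \times \SU(2)$ if $v$ is finite and $\mathcal{W}_v = W_{k_v}$ otherwise. A \emph{family} of dimension $n$ over $k$ is a collection $\phi = (\phi_v)$ of isomorphism classes of continuous semisimple $n$-dimensional representations of the groups $\mathcal{W}_v$, almost all unramified. Sums, tensor products, duals, exterior powers and induction are defined place by place. We write $\phi_{k'}$ for the restriction of $\phi$ to a finite extension $k'$. A representation of $W_k$ gives a family, trivial on $\SU(2)$, and is determined by it. We do not distinguish between the two.

The local Langlands correspondence~\cite{HT, Henniart1} attaches a family to each irreducible admissible representation of $\GL_n(\A_k)$, and preserves the $L$-factors and $\epsilon$-factors of pairs. We call a family \emph{cuspidal} if it comes from a unitary cuspidal representation, and \emph{automorphic} if it is a direct sum of cuspidal families. These are conditions at every place. We call $\phi$ \emph{nice} if the complete $L$-functions of $\phi$ and $\phi^\vee$ are entire, bounded in vertical strips, and satisfy $L(s, \phi) = \epsilon(s, \phi) L(1 - s, \phi^\vee)$.

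Each $\phi_v$ is determined by its trace. If $\phi_{k'} = \phi'_{k'}$ then, by the definition of restriction,
\begin{equation} \label{eq:trace}
\tr \phi_v(x) = \tr \phi'_v(x) \quad \text{whenever $x \in \mathcal{W}_v$ fixes a $k$-embedding $k' \to \overline{k_v}$.}
\end{equation}

\subsection{Known results} Besides the converse theorem, stated in Section \ref{se:converse}, the proofs of Theorems \ref{thm:induction} and \ref{thm:basechange} use the following.

\smallskip
\noindent \textbf{(A)} \emph{Rankin--Selberg theory} \cite{JS, GS, Cogdell}. The cuspidal summands of an automorphic family are determined by almost all of its components. If $\phi$ and $\tau$ are cuspidal then $\phi \otimes \tau$ is nice unless $\tau = \phi^\vee \otimes |\cdot|^{it}$ for some real $t$. The Euler product of $L(s, \phi \otimes \phi^\vee)$ converges absolutely for $\Re s > 1$ and has a simple pole at $s = 1$. Comparing poles at $s = 1$ shows that a representation of $W_k$ which is automorphic is cuspidal exactly when it is irreducible. Every component of a cuspidal family has the form
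\begin{equation} \label{eq:exponents}
\bigoplus_{j} \delta_j \otimes |\cdot|^{r_j} \quad \text{with $\delta_j$ unitary and $-\tfrac12 < r_j < \tfrac12$.}
\end{equation}

\smallskip
\noindent \textbf{(B)} \emph{Cyclic extensions} \cite[Chapter 3]{AC}, \cite{Henniart3}, \cite[Lemma VII.2.6]{HT}. Let $k'/k$ be cyclic of prime degree and let $\omega$ be a non-trivial character of $\Gal(k'/k)$. Restriction and induction along $k'/k$ preserve automorphy. Let $\phi$ be cuspidal over $k$. If $\phi \otimes \omega \neq \phi$ then $\phi_{k'}$ is cuspidal, and otherwise $\phi$ is induced from a cuspidal family over $k'$. Every Galois invariant cuspidal family over $k'$ is the restriction of a cuspidal family over $k$, which is unique up to twisting by powers of $\omega$.

\smallskip
\noindent \textbf{(C)} \emph{The Langlands--Tunnell theorem} \cite{Langlands, Tunnell}. Every two-dimensional representation of $W_k$ with solvable image is automorphic.

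\smallskip
\noindent \textbf{(D)} \emph{The exterior square lift} \cite[Theorem A]{Kim1}, completed at the places above $2$ and $3$ in \cite{Henniart2}. If $\phi$ is cuspidal of dimension four then $\wedge^2 \phi$ is automorphic.

\section{Proof of Theorem \ref{thm:induction} and Theorem \ref{thm:basechange}}

For an extension $K/F$ consider the following two statements.
\begin{itemize}
\item[] $\mathrm{AI}$: the family $\Ind_K^F \theta$ is automorphic for every Hecke character $\theta$ of $K$.
\item[] $\mathrm{BC}_n$: the family $\phi_K$ is automorphic for every automorphic family $\phi$ over $F$ of dimension at most $n$.
\end{itemize}
The statement $\mathrm{BC}_1$ always holds, by composition with the norm. Both theorems rest on three propositions. The first is the circle described in the introduction, and its proof is the method of \cite{JPSS1, JPSS2}.

\begin{proposition} \label{prop:circle}
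Let $K/F$ have degree $d \geq 3$. Then $\mathrm{BC}_{d-2}$ implies $\mathrm{AI}$, and $\mathrm{AI}$ implies $\mathrm{BC}_3$.
\end{proposition}

The other two provide the points of entry. We say that a quartic extension is of \emph{type} $G$ if its Galois closure has group $G$.

\begin{proposition} \label{prop:A4}
The statement $\mathrm{AI}$ holds for every quartic extension of type $A_4$.
\end{proposition}

\begin{proposition} \label{prop:S4}
Suppose that $\mathrm{BC}_2$ holds for all cubic extensions of number fields and for all quartic extensions of type $A_4$. Then it holds for all quartic extensions of type $S_4$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:induction} and \ref{thm:basechange}]
We check $\mathrm{AI}$ and $\mathrm{BC}_3$ for every extension of degree at most four. For quadratic extensions, and for quartic extensions with an intermediate field, both follow from (B). For cubic extensions both follow from $\mathrm{BC}_1$ and Proposition \ref{prop:circle}. For type $A_4$, Proposition \ref{prop:A4} gives $\mathrm{AI}$, and then Proposition \ref{prop:circle} gives $\mathrm{BC}_3$. The hypothesis of Proposition \ref{prop:S4} is now verified. Hence $\mathrm{BC}_2$ holds for type $S_4$, and Proposition \ref{prop:circle} gives first $\mathrm{AI}$ and then $\mathrm{BC}_3$.

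The cuspidality criterion in Theorem \ref{thm:induction} is contained in (A). Theorem \ref{thm:basechange} follows by applying $\mathrm{BC}_3$ at each step of the tower.
\end{proof}

\section{Proof of Proposition \ref{prop:circle}} \label{se:converse}

We use the converse theorem of Cogdell and Piatetski-Shapiro \cite[Theorem 2]{CPS1}, \cite[Theorem 2]{CPS2} in the following form. Let $n \geq 2$ and let $\Pi$ be an irreducible admissible generic representation of $\GL_n(\A_k)$, with automorphic central character and with an Euler product that converges in some half-plane. Let $\phi$ be its family and let $S$ be a finite set of finite places. Suppose that $\phi \otimes \tau$ is nice for every cuspidal $\tau$ of dimension at most $\max(1, n-2)$ that is unramified on $S$. Then $\Pi$ agrees outside $S$ with an automorphic representation.

The places in $S$ can be recovered by using two different sets, as in \cite{KS}.

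\begin{lemma} \label{le:converse}
Let $\phi$ be a family of dimension $n \geq 2$ over $k$ with the following properties.
\begin{enumerate}
\item The family $\det \phi$ is a Hecke character, and every $\phi_v$ has the form \eqref{eq:exponents}.
\item For every $\varepsilon > 0$ there are infinitely many $v$ at which all the exponents in \eqref{eq:exponents} satisfy $|r_j| \leq \varepsilon$.
\item There are disjoint finite sets of finite places $S_1, S_2$ and Hecke characters $\chi_1, \chi_2$ such that, for $i = 1, 2$, the family $\phi \otimes \chi_i \otimes \tau$ is nice for every cuspidal $\tau$ of dimension at most $\max(1, n-2)$ that is unramified on $S_i$.
\end{enumerate}
Then $\phi$ is automorphic.
\end{lemma}

\begin{proof}
By the first property the representation $\Pi$ attached to $\phi$ is generic and its Euler product converges in a half-plane. Apply the converse theorem to $\Pi \otimes \chi_1$ and remove the twist. We get an automorphic representation $\Pi'$ that agrees with $\Pi$ outside $S_1$. By \cite{Notion} it is a constituent of a representation induced from $\bigotimes_j \pi_j |\det|^{t_j}$, where $\pi_j$ is unitary cuspidal on $\GL_{n_j}(\A_k)$ and $t_j$ is real.

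At almost every $v$ the $j$th factor contributes $n_j$ Frobenius eigenvalues of $\phi_v$, whose product has modulus $q_v^{-n_j t_j}$. The second property therefore forces $t_j = 0$ for all $j$. Induction from unitary representations is irreducible for $\GL_n$, so the family of $\Pi'$ is the sum of the families of the $\pi_j$.

Thus $\phi$ agrees with an automorphic family outside $S_1$, and likewise with an automorphic family outside $S_2$. These two families are equal by (A). As $S_1 \cap S_2 = \emptyset$, they are equal to $\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circle}]
For a family $\tau$ over $F$ and a Hecke character $\theta$ of $K$ we have $\Ind_K^F (\tau_K \otimes \theta) = \tau \otimes \Ind_K^F \theta$. Local $L$-factors are invariant under induction. So is the global $\epsilon$-factor, because the product of the local Langlands constants is $1$. Hence
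\begin{equation} \label{eq:projection}
\tau_K \otimes \theta \ \text{ is nice} \iff \tau \otimes \Ind_K^F \theta \ \text{ is nice}.
\end{equation}

Assume $\mathrm{BC}_{d-2}$ and let $\rho = \Ind_K^F \theta$. Since $\rho$ is a unitary representation of $W_F$ it has the first two properties in Lemma \ref{le:converse}. Pick a finite place $v$ of $F$ that splits completely in $K$ and above which $\theta$ is unramified. Pick a Hecke character $\chi$ of $F$ that is ramified at $v$. Let $\tau$ be cuspidal over $F$, of dimension at most $d - 2$ and unramified at $v$. Then $\tau_K$ is automorphic and its cuspidal summands are unramified above $v$, while $\chi_K \theta$ is ramified there. So $\tau_K \otimes \chi_K \theta$ is nice by (A), and $\rho \otimes \chi \otimes \tau$ is nice by \eqref{eq:projection}. Two choices of $v$ give the third property. Hence $\rho$ is automorphic.

Now assume $\mathrm{AI}$, and let $\phi$ be cuspidal over $F$ of dimension $2$ or $3$. We apply Lemma \ref{le:converse} to $\phi_K$. The first property is inherited from $\phi$. For the second, let $A_v$ be the Frobenius class of $\phi$ at an unramified place. By unitarity its eigenvalues are permuted by $z \mapsto 1/\overline{z}$. So either they all have modulus $1$, or two of them are $u q_v^{r}$ and $u q_v^{-r}$ with $|u| = 1$ and $r > 0$, and the remaining one, if any, has modulus $1$. In the latter case $|\tr A_v| \geq q_v^{r} - 1$. By (A) the series $\sum_v |\tr A_v|^2 q_v^{-1-\varepsilon}$ converges, so we cannot have $r > \varepsilon$ at almost all $v$. Restriction to $K$ does not change the exponents, and the second property follows.

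For the third, pick a finite place $v$ that splits completely in $K$ and at which $\phi$ is unramified, and pick $\chi$ ramified at $v$. Let $\theta$ be any Hecke character of $K$ that is unramified above $v$. The cuspidal summands of $\Ind_K^F \theta$ are unramified at $v$, while $\phi \otimes \chi$ is ramified there. So $\phi \otimes \chi \otimes \Ind_K^F \theta$ is nice by (A), and $\phi_K \otimes \chi_K \otimes \theta$ is nice by \eqref{eq:projection}. We take for $S_1$ and $S_2$ the sets of places above two such $v$.
\end{proof}

\section{Proof of Proposition \ref{prop:A4}}

A descent along a cyclic cubic extension determines eigenvalues only up to cube roots of unity. The first lemma shows that in our situation the exterior square and the determinant remove this ambiguity. Let $\zeta = e^{2\pi i/3}$.

\begin{lemma} \label{le:eigenvalues}
Let $a, b \in \C^\times$. Suppose that $x_1, \ldots, x_4$ have cubes $a^3, b^3, b^3, b^3$ and product $ab^3$, and that the multiset $\{x_i x_j : i < j\}$ is invariant under multiplication by $\zeta$. Then $\{x_1, \ldots, x_4\} = \{a, b, \zeta b, \zeta^2 b\}$ as multisets.
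\end{lemma}

\begin{proof}
It is enough to show that $b$, $\zeta b$ and $\zeta^2 b$ all occur, since the product then determines the fourth number.

Suppose that $a^3 \neq b^3$. The products with cube $a^3 b^3$ are exactly $x_1 x_2$, $x_1 x_3$ and $x_1 x_4$. Multiplication by $\zeta$ preserves cubes, so it permutes these three. Hence $\{x_2, x_3, x_4\} = \{b, \zeta b, \zeta^2 b\}$.

Suppose that $a^3 = b^3$. Then every $x_i$ lies in $\{b, \zeta b, \zeta^2 b\}$, and each of the values $b^2, \zeta b^2, \zeta^2 b^2$ is taken by exactly two of the six products. If the $x_i$ took at most two values, with multiplicities $(4,0)$, $(3,1)$ or $(2,2)$, then some product would occur $6$, $3$ or $4$ times respectively.
\end{proof}

Let $K/F$ be of type $A_4$, with Galois closure $N$. Let $L \subset N$ be the fixed field of the Klein four-group, so that $L/F$ is cyclic cubic, and let $\omega$ be a non-trivial character of $\Gal(L/F)$. Put $\rho = \Ind_K^F \theta$. The space of $\rho$ has a basis $e_1, \ldots, e_4$ such that $W_F$ permutes the lines $\C e_i$ through $A_4$. The subgroup $W_N$ acts on them by Hecke characters $\theta_1, \ldots, \theta_4$ of $N$, and $\Gal(N/F) = A_4$ permutes these characters in the same way. Since $A_4$ is doubly transitive, the $\theta_i$ are either all equal or pairwise distinct.

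\begin{lemma} \label{le:twist}
Suppose that the $\theta_i$ are distinct, and let $\phi$ be a cuspidal family over $F$ with $\phi_L = \rho_L$. Then $(\wedge^2 \phi) \otimes \omega = \wedge^2 \phi$.
\end{lemma}

\begin{proof}
The group $W_L$ preserves each of the three planes spanned by $e_i \wedge e_j$ and $e_k \wedge e_l$, where $\{i,j,k,l\} = \{1,2,3,4\}$, and it interchanges the two lines in each plane. So each plane is induced from a character of a quadratic extension of $L$. By (B) the family $\wedge^2 \rho_L$ is automorphic, and its cuspidal summands have dimension at most two.

By (D) the family $\wedge^2 \phi$ is automorphic. Suppose that it has a cuspidal summand $\tau$ with $\tau \otimes \omega \neq \tau$. By (B) and (A), $\tau_L$ is a cuspidal summand of $\wedge^2 \rho_L$, so $\dim \tau \leq 2$. For the same reasons $\tau_N$ is a sum of one or two of the summands of
$$
\wedge^2 \rho_N = \bigoplus_{i < j} \theta_i \theta_j .
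$$
Since $\tau$ is defined over $F$, the group $A_4$ permutes the characters in $\tau_N$. It has no subgroup of index two, so it fixes them. Thus some $\theta_i \theta_j$ is fixed by $A_4$. Applying a $3$-cycle that fixes $i$ we get $\theta_j = \theta_k$ with $k \neq j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A4}]
Suppose first that the $\theta_i$ are equal. Then $W_N$ acts by scalars. The irreducible constituents of $\rho_L$ are projective representations of the Klein four-group, so they have dimension at most two. An irreducible constituent of $\rho$ either stays irreducible on $W_L$ or is induced from $W_L$. It is therefore a character, or a two-dimensional representation with solvable image, or induced from a character of $W_L$. By (B) and (C), $\rho$ is automorphic.

Suppose now that the $\theta_i$ are distinct. The Klein four-group permutes them simply transitively, so $\rho_L = \Ind_N^L \theta_1$ is irreducible. It is automorphic by two quadratic inductions, hence cuspidal, and it is invariant under $\Gal(L/F)$. By (B) there is a cuspidal family $\phi$ over $F$ with $\phi_L = \rho_L$. The Hecke characters $\det \phi$ and $\det \rho$ agree over $L$, so they differ by a power of $\omega$. Twisting $\phi$ by $\omega$ multiplies its determinant by $\omega^4 = \omega$. We may therefore assume that
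$$
\det \phi = \det \rho .
$$

We claim that $\phi = \rho$. Let $v$ be any place of $F$. Since $\phi_L = \rho_L$, the representation $\phi_v$ factors through $W_{F_v}$. Let $x \in W_{F_v}$. If $\omega(x) = 1$ then $\tr \phi_v(x) = \tr \rho_v(x)$ by \eqref{eq:trace}. Otherwise $x$ permutes the lines $\C e_i$ as a $3$-cycle, so the eigenvalues of $\rho_v(x)$ are $a, b, \zeta b, \zeta^2 b$ for some $a$ and $b$. The element $x^3$ acts trivially on $L$, so $\phi_v(x)^3$ has eigenvalues $a^3, b^3, b^3, b^3$. Moreover $\det \phi_v(x) = a b^3$. By Lemma \ref{le:twist} the eigenvalues of $\wedge^2 \phi_v(x)$ are invariant under multiplication by $\omega(x) = \zeta^{\pm 1}$. Lemma \ref{le:eigenvalues} now shows that $\phi_v(x)$ and $\rho_v(x)$ have the same eigenvalues. Hence $\phi_v$ and $\rho_v$ have the same trace, and $\rho = \phi$ is cuspidal.
\end{proof}

\section{Proof of Proposition \ref{prop:S4}}

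We begin with the forms that do not stay cuspidal over the Galois closure. The following lemma is well known.

\begin{lemma} \label{le:degenerate}
Let $N/F$ be a solvable Galois extension and let $\phi$ be a two-dimensional automorphic family over $F$. If $\phi_N$ is not cuspidal then $\phi$ is a representation of $W_F$ with solvable image.
\end{lemma}

\begin{proof}
Write $N/F$ as a tower of cyclic extensions of prime degree. By (B) the restriction of $\phi$ to each field of the tower is automorphic, and $\phi_N$ is a sum of two Hecke characters. We descend one step $k'/k$ at a time. Suppose that $\phi_{k'}$ is a representation of $W_{k'}$ with solvable image.

If $\phi_{k'}$ is reducible then by (B) the family $\phi_k$ is a sum of two characters or is induced from a character of $W_{k'}$. If $\phi_{k'}$ is irreducible then, being invariant under the cyclic group $\Gal(k'/k)$, it extends to a representation $\sigma$ of $W_k$. The image of $\sigma$ is solvable, so $\sigma$ is cuspidal by (C). By the uniqueness in (B), $\phi_k$ is a twist of $\sigma$. In every case $\phi_k$ is a representation of $W_k$ with solvable image.
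\end{proof}

For the remaining forms we adapt the argument of Tunnell~\cite{Tunnell}, with $K$ as the ground field and with the family $\phi_K$ in place of an octahedral representation.

\begin{proof}[Proof of Proposition \ref{prop:S4}]
Let $K/F$ be of type $S_4$, with Galois closure $N$, and let $\phi$ be cuspidal over $F$ of dimension two. If $\phi_N$ is not cuspidal then $\phi_K$ is automorphic by Lemma \ref{le:degenerate} and (C). So assume that $\phi_N$ is cuspidal.

Let $E$ be the quadratic extension of $F$ fixed by $A_4$, and let $M$ be a cubic extension of $F$ fixed by a Sylow $2$-subgroup. We have $\Gal(N/K) = S_3$. Inside this group $KE$ is the fixed field of the subgroup of order three, and $KM$ is the fixed field of a subgroup of order two.

The extension $KE/E$ is quartic of type $A_4$. So $\phi_{KE}$ is automorphic, by (B) and the hypothesis. The extension $KM/M$ is a tower of two quadratic extensions, because $\Gal(N/M)$ is a $2$-group. So $\phi_{KM}$ is automorphic, by the hypothesis and (B). Both families are cuspidal, since $N$ is cyclic over $KE$ and over $KM$ and $\phi_N$ is cuspidal.

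The family $\phi_{KE}$ is invariant under $\Gal(KE/K)$. By (B) there is a cuspidal family $\psi$ over $K$ with $\psi_{KE} = \phi_{KE}$. By the hypothesis for the cubic extension $KM/K$, the family $\psi_{KM}$ is automorphic. Its restriction to $N$ is $\phi_N$, so it is cuspidal. By (B) it equals either $\phi_{KM}$ or the twist of $\phi_{KM}$ by the quadratic character of $N/KM$. That character is the restriction of the quadratic character of $KE/K$. After twisting $\psi$ by the latter if necessary, we have
$$
\psi_{KE} = \phi_{KE} \quad \text{and} \quad \psi_{KM} = \phi_{KM} .
$$
Every element of $S_3$ lies in a subgroup of order three or of order two. Hence every element of every local Weil group of $K$ fixes a $K$-embedding of $KE$ or of $KM$. By \eqref{eq:trace} we conclude that $\phi_K = \psi$.
\end{proof}

\section{Proof of Corollary \ref{cor:four} and Theorem \ref{thm:three}}

We recall the structure of primitive solvable linear groups. Let $\rho$ be an irreducible Artin representation of dimension $n \geq 2$ with solvable image, and suppose that it is not induced from a proper subgroup. Let $G \subset \GL_n(\C)$ be the group generated by its image and the scalars. By Clifford's theorem every abelian normal subgroup of $G$ is scalar. Let $V$ be a minimal normal subgroup of $G/\C^\times$, which is elementary abelian, and let $P \subset G$ be its preimage. The centre of $P$ is scalar, so the commutator is a non-degenerate alternating pairing on $V$. It follows that $|V| = m^2$ and that $P$ spans a copy of the matrix algebra $M_m(\C)$, where $m > 1$ divides $n$. Conjugation gives a homomorphism
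$$
h : \Gal(\overline{F}/F) \longrightarrow \Sp(V),
$$
whose image $H$ acts irreducibly on $V$.

\begin{proof}[Proof of Corollary \ref{cor:four}]
If $\rho$ is induced from a quartic extension we apply Theorem \ref{thm:induction}. If it is induced from a quadratic extension we apply (C) and (B). In the remaining case we show that $G$ preserves a decomposition $\C^4 = \C^2 \otimes \C^2$, possibly interchanging the factors. Then $G$ lies in $\GO_4(\C)$, and by \cite[Theorem A]{Ramakrishnan} every Artin representation with solvable image in $\GO_4(\C)$ corresponds at almost all places to an automorphic representation, which is cuspidal if $\rho$ is irreducible.

If $m = 2$ the span of $P$ gives the decomposition. If $m = 4$ then $H$ is an irreducible subgroup of $\Sp_4(\mathbb{F}_2) \cong S_6$, so it has no non-trivial normal $2$-subgroup. Being solvable of order prime to $5$, it has a non-trivial normal $3$-subgroup. A non-trivial $3$-subgroup of $S_6$ lies in a unique Sylow $3$-subgroup, so $H$ normalizes a Sylow $3$-subgroup. The latter splits $V$ into two orthogonal planes, which are its isotypic components and are therefore permuted by $H$. Their preimages in $P$ span two commuting copies of $M_2(\C)$ that are permuted by $G$.
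\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:three}]
If $\rho$ is induced then it is cuspidal by cubic automorphic induction. Otherwise $m = 3$ and $V = \mathbb{F}_3^2$, and the irreducible subgroup $H$ of $\SL_2(\mathbb{F}_3)$ is cyclic of order four, or the quaternion group $Q_8$, or all of $\SL_2(\mathbb{F}_3)$. An element of $G$ that acts trivially on $V$ induces an inner automorphism of $P$, so it lies in $P$ by Schur's lemma. The three cases thus correspond to projective images of order $36$, $72$ and $216$.

If a subgroup $H' \subset H$ stabilizes a line in $V$, then the restriction of $\rho$ to $h^{-1}(H')$ is irreducible and its image normalizes a non-scalar abelian subgroup of $P$. This restriction is then induced from a cubic extension, hence cuspidal. Let $N$ and $L$ be the fixed fields of $h^{-1}(\{\pm 1\})$ and $h^{-1}(H \cap Q_8)$. Both are Galois over $F$, the extension $N/L$ is quadratic or biquadratic, and $\rho_N$ is cuspidal.

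We claim that over each field $k$ between $L$ and $N$ there is exactly one cuspidal family with restriction $\rho_N$ and determinant $\det \rho_k$. Suppose this is known over a quadratic extension $k' \subset N$ of $k$. By uniqueness the family over $k'$ is Galois invariant, so by (B) it descends to $k$, uniquely up to the quadratic character $\eta$ of $k'/k$. Twisting by $\eta$ multiplies the determinant by $\eta^3 = \eta$, so exactly one descent has determinant $\det \rho_k$. This proves the claim. Let $\psi$ be the family obtained over $L$.

Let $v$ be a finite place of $L$ at which $\psi$ and $\rho_L$ are unramified, and let $g$ be a Frobenius element at $v$. If $h(g) = \pm 1$ then $v$ splits completely in $N$ and $\psi_v = \rho_v$. Otherwise $h(g)$ has order four. Then $\rho(g)^4$ lies in $P$ and commutes with $\rho(g)$, so it is scalar. The algebra $M_3(\C)$ is the direct sum of nine lines indexed by $V$, and conjugation by $\rho(g)$ permutes the eight non-scalar lines in two $4$-cycles. So the centralizer of $\rho(g)$ has dimension three. The eigenvalues of $\rho(g)$ are therefore distinct and have equal fourth powers, that is, they are $c, ic, -ic$ for some $c$ with $|c| = 1$. The matrices $\psi_v(g)$ and $\rho(g)$ have conjugate squares and equal determinants. Hence the eigenvalues of $\psi_v(g)$ are
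$$
\{c, ic, -ic\}, \quad \{-c, ic, ic\} \quad \text{or} \quad \{-c, -ic, -ic\}.
$$
Let $\mathcal{B}_L$ be the set of places at which one of the last two cases occurs. At these places $|\tr \psi_v(g)|^2 = 5$, while $|\tr \rho(g)|^2 = 1$. As $s \to 1^+$ we get
$$
4 \sum_{v \in \mathcal{B}_L} q_v^{-s} = \log L(s, \psi \otimes \psi^\vee) - \log L(s, \rho_L \otimes \rho_L^\vee) + O(1) = O(1),
$$
because both $L$-functions have a simple pole at $s = 1$. If $H \subset Q_8$ then $L = F$ and we are done.

Finally let $H = \SL_2(\mathbb{F}_3)$. Then $\Gal(N/F) = A_4$ and $L/F$ is cyclic cubic. The stabilizer in $H$ of a line in $V$ has order six. It cuts out a quartic extension $K/F$ with $KL = N$, and $\rho_K$ is cuspidal. By uniqueness $\psi$ is invariant under $\Gal(L/F)$, so $\psi = \phi_L$ for a cuspidal family $\phi$ over $F$. By Theorem \ref{thm:basechange} the family $\phi_K$ is automorphic, and its restriction to $N$ is the cuspidal family $\rho_N$. By (B) it is a twist of $\rho_K$ by a character of $\Gal(N/K) \cong \Gal(L/F)$. After twisting $\phi$ we therefore have
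$$
\phi_L = \psi \quad \text{and} \quad \phi_K = \rho_K .
$$
Let $v$ be a finite place of $F$ at which $\phi$ and $\rho$ are unramified. If $v$ is inert in $L$ then its Frobenius is a $3$-cycle in $A_4$, so $K$ has a place of degree one above $v$, and $\phi_v = \rho_v$. If $v$ splits in $L$ then $\phi_v = \rho_v$ unless $v$ lies below a place of $\mathcal{B}_L$, which has the same norm. The theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC}
J.~Arthur and L.~Clozel.
\newblock {\em Simple algebras, base change, and the advanced theory of the trace formula}.
\newblock Ann. of Math. Studies 120, Princeton University Press, 1989.

\bibitem{BCDT}
C.~Breuil, B.~Conrad, F.~Diamond, and R.~Taylor.
\newblock On the modularity of elliptic curves over $\mathbb{Q}$: wild $3$-adic exercises.
\newblock {\em J. Amer. Math. Soc.}, 14:843--939, 2001.

\bibitem{Cogdell}
J.~W. Cogdell.
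\newblock Lectures on $L$-functions, converse theorems, and functoriality for $\GL_n$.
\newblock In {\em Lectures on automorphic $L$-functions}, Fields Inst. Monogr. 20, Amer. Math. Soc., 2004.

\bibitem{CPS1}
J.~W. Cogdell and I.~I. Piatetski-Shapiro.
\newblock Converse theorems for $\GL_n$.
\newblock {\em Publ. Math. IH\'ES}, 79:157--214, 1994.

\bibitem{CPS2}
J.~W. Cogdell and I.~I. Piatetski-Shapiro.
\newblock Converse theorems for $\GL_n$, II.
\newblock {\em J. Reine Angew. Math.}, 507:165--188, 1999.

\bibitem{Dieulefait}
L.~Dieulefait.
\newblock Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change.
\newblock {\em J. Math. Pures Appl.}, 104:619--656, 2015.

\bibitem{Gan}
W.~T. Gan.
\newblock Triality and adjoint lifting for $\GL(3)$.
\newblock Preprint, 2025.

\bibitem{GS}
S.~Gelbart and F.~Shahidi.
\newblock Boundedness of automorphic $L$-functions in vertical strips.
\newblock {\em J. Amer. Math. Soc.}, 14:79--107, 2001.

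\bibitem{Harris}
M.~Harris.
\newblock The local Langlands conjecture for $\GL(n)$ over a $p$-adic field, $n < p$.
\newblock {\em Invent. Math.}, 134:177--210, 1998.

\bibitem{HT}
M.~Harris and R.~Taylor.
\newblock {\em The geometry and cohomology of some simple Shimura varieties}.
\newblock Ann. of Math. Studies 151, Princeton University Press, 2001.

\bibitem{Henniart1}
G.~Henniart.
\newblock Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique.
\newblock {\em Invent. Math.}, 139:439--455, 2000.

\bibitem{Henniart2}
G.~Henniart.
\newblock Sur la fonctorialit\'e, pour $\GL(4)$, donn\'ee par le carr\'e ext\'erieur.
\newblock {\em Mosc. Math. J.}, 9:33--45, 2009.

\bibitem{Henniart3}
G.~Henniart.
\newblock Induction automorphe globale pour les corps de nombres.
\newblock {\em Bull. Soc. Math. France}, 140:1--17, 2012.

\bibitem{JPSS1}
H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~Shalika.
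\newblock Automorphic forms on $\GL(3)$, II.
\newblock {\em Ann. of Math.}, 109:213--258, 1979.

\bibitem{JPSS2}
H.~Jacquet, I.~I. Piatetski-Shapiro, and J.~Shalika.
\newblock Rel\`evement cubique non normal.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 292:567--571, 1981.

\bibitem{JS}
H.~Jacquet and J.~Shalika.
\newblock On Euler products and the classification of automorphic representations, I and II.
\newblock {\em Amer. J. Math.}, 103:499--558 and 777--815, 1981.

\bibitem{Kim1}
H.~H. Kim.
\newblock Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$.
\newblock {\em J. Amer. Math. Soc.}, 16:139--183, 2003.

\bibitem{Kim2}
H.~H. Kim.
\newblock An example of non-normal quintic automorphic induction and modularity of symmetric powers of cusp forms of icosahedral type.
\newblock {\em Invent. Math.}, 156:495--502, 2004.

\bibitem{KS}
H.~H. Kim and F.~Shahidi.
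\newblock Functorial products for $\GL_2 \times \GL_3$ and the symmetric cube for $\GL_2$.
\newblock {\em Ann. of Math.}, 155:837--893, 2002.

\bibitem{Notion}
R.~P. Langlands.
\newblock On the notion of an automorphic representation.
\newblock In {\em Proc. Sympos. Pure Math.} 33, Part 1, pages 203--207, Amer. Math. Soc., 1979.

\bibitem{Langlands}
R.~P. Langlands.
\newblock {\em Base change for $\GL(2)$}.
\newblock Ann. of Math. Studies 96, Princeton University Press, 1980.

\bibitem{Lapid}
E.~M. Lapid.
\newblock A note on the global Langlands conjecture.
\newblock {\em Doc. Math.}, 3:285--296, 1998.

\bibitem{Martin1}
K.~Martin.
\newblock A symplectic case of Artin's conjecture.
\newblock {\em Math. Res. Lett.}, 10:483--492, 2003.

\bibitem{Martin2}
K.~Martin.
\newblock Modularity of hypertetrahedral representations.
\newblock {\em C. R. Math. Acad. Sci. Paris}, 339:99--102, 2004.

\bibitem{MartinThesis}
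K.~Martin.
\newblock {\em Four-dimensional Galois representations of solvable type and automorphic forms}.
\newblock PhD thesis, California Institute of Technology, 2004.

\bibitem{Ramakrishnan}
D.~Ramakrishnan.
\newblock Modularity of solvable Artin representations of $\GO(4)$-type.
\newblock {\em Int. Math. Res. Not.}, 2002(1):1--54, 2002.

\bibitem{Tunnell}
J.~Tunnell.
\newblock Artin's conjecture for representations of octahedral type.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 5:173--175, 1981.

\end{thebibliography}

\end{document}
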